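\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\mc}{\mathcal}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bG}{\mathbf G}
\newcommand{\ps}{\mathsf s}
\newcommand{\pt}{\mathsf t}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PSU}{\mathrm{PSU}}
\newcommand{\PSp}{\mathrm{PSp}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Primitive generalized quadrangles]{All but finitely many generalized quadrangles with a point-primitive and line-primitive automorphism group are classical}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mc S$ be a finite thick generalized quadrangle with an automorphism group $G$ that is primitive on points and on lines. We prove that if the number of points exceeds an effectively computable absolute constant, then $\mc S$ is, up to duality, one of $W(3,q)$, $H(3,q^2)$ and $H(4,q^2)$. Nothing is assumed about the socle of $G$, and $G$ is not assumed to be flag-transitive.

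\medskip
\noindent Keywords: Generalized quadrangle; point-primitive; line-primitive; Runge's method.
\end{abstract}

\maketitle

\section{Introduction}

Generalized polygons go back to the work of Tits \cite{Tits} on groups of Lie type. This paper concerns \emph{generalized quadrangles}, the point--line geometries whose incidence graph has diameter $4$ and girth $8$. Such a geometry is \emph{thick} if every vertex of this graph has at least three neighbours. A finite thick generalized quadrangle $\mc S$ has an \emph{order} $(s,t)$: there are $s+1$ points on each line and $t+1$ lines through each point. We write $\Aut(\mc S)$ for the group of permutations of the points and of the lines that preserve incidence.

The \emph{classical} examples are the symplectic quadrangle $W(3,q)$, the Hermitian quadrangles $H(3,q^2)$ and $H(4,q^2)$, and their duals. They arise from the maximal parabolic subgroups of $\PSp_4(q)$, $\PSU_4(q)$ and $\PSU_5(q)$, respectively. These groups are primitive on points, primitive on lines and transitive on flags.

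Much work has gone into deciding which of these properties characterize the classical examples. Kantor \cite{Kantor} conjectured that, up to duality, only two finite flag-transitive generalized quadrangles are non-classical. This is known under stronger transitivity hypotheses \cite{BVM,BLS1,BLS2}, and Burness, Feng and Lu \cite{BFL} have recently shown that $\mc S$ is classical if it has a flag-transitive group that is also primitive on points and lines. Far less is known without flag-transitivity. Bamberg, Giudici, Morris, Royle and Spiga \cite{BGMRS} proved that a point-primitive and line-primitive group is almost simple, and the possible socles have since been examined one family at a time. The families settled so far are the sporadic groups \cite{BGMRS,BE}, $\PSL_2(q)$ \cite{FL}, $\PSU_3(q)$ \cite{LZZ}, the Suzuki and Ree groups \cite{ABG,Aru}, and $\PSp_4(q)$. In the last case, Ou and Lu \cite{OL} showed that for $q\ge3$ only $W(3,q)$ and $H(3,4)$ occur, up to duality.

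We extend the theorem of Ou and Lu to all socles, apart from finitely many groups.

\begin{theorem}\label{main}
There is an effectively computable absolute constant $n_0$ with the following property. Let $\mc S$ be a finite thick generalized quadrangle with more than $n_0$ points, and let $G\le\Aut(\mc S)$ be primitive on the points and on the lines. Then, up to duality, $\mc S$ is isomorphic to $W(3,q)$, $H(3,q^2)$ or $H(4,q^2)$, and the socle of $G$ is $\PSp_4(q)$, $\PSU_4(q)$ or $\PSU_5(q)$, respectively.
\end{theorem}

Thus there are only finitely many non-classical point-primitive and line-primitive generalized quadrangles. One expects that there are none, and we do not prove this. Theorem \ref{main} reduces that statement to a finite problem, but we give no numerical value for $n_0$. In particular, the theorem does not replace the results above for small groups.

The main difficulty lies with groups of bounded rank over large fields. Without flag-transitivity the stabilizers may be very small, and the earlier papers treat each pair of maximal subgroups separately. We treat all pairs at once. The numbers of points and lines have the form $V_1(x)/c_1$ and $V_2(x)/c_2$, where $x$ is a root of the field size, the $V_i$ are monic polynomials whose nonzero roots are roots of unity, and the $c_i$ are small positive integers. Runge's method forces $s$ and $t$ to be polynomials in $x$. The constant terms of these polynomials then show that a stabilizer is parabolic, and their symmetry identifies the Weyl group.

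Section \ref{sec:back} contains the facts about quadrangles and polynomials that we need. Section \ref{sec:max} describes the indices of maximal subgroups in groups of Lie type, and Theorem \ref{main} is proved in Section \ref{sec:proof}.

\section{Background on generalized quadrangles and polynomials}\label{sec:back}

From now on $\mc S$ is a finite thick generalized quadrangle of order $(s,t)$, with $v$ points and $w$ lines.

\subsection{Parameters and fixed points}

\begin{lemma}[{\cite[1.2.1--1.2.3]{PT}}]\label{param}
The following hold:
\begin{enumerate}
\item $v=(s+1)(st+1)$ and $w=(t+1)(st+1)$;
\item $s+t$ divides $st(s+1)(t+1)$;
\item $s\le t^2$ and $t\le s^2$.
\end{enumerate}
\end{lemma}

By (3) we have $w/v\le s+1\le v^{1/2}$. So $w\le v^{3/2}$, and dually $v\le w^{3/2}$. The next lemma is the general form of a computation made for particular ratios in \cite{OL}.

\begin{lemma}\label{ratio}
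If $a(s+1)=b(t+1)$ for distinct positive integers $a$ and $b$, then $v\le64\max(a,b)^{12}$.
\end{lemma}

\begin{proof}
Modulo $s+t$ we have $(a+b)s\equiv b-a$, and $s^2(s^2-1)\equiv0$ by Lemma \ref{param}(2). Hence
\[
0\equiv(a+b)^4s^2(s^2-1)\equiv-4ab(a-b)^2\pmod{s+t}.
\]
Therefore $s+t\le4\max(a,b)^4$. The result follows since $v\le(s+t)^3$.
\end{proof}

\begin{lemma}[{\cite[Theorem 1.3]{BPP}}]\label{fix}
If $v>27$, then every nontrivial automorphism of $\mc S$ fixes fewer than $v^{4/5}$ points. Consequently, if $T\le\Aut(\mc S)$ is point-transitive, $\alpha$ is a point and $1\ne g\in T$, then
\[
\frac{|g^T\cap T_\alpha|}{|g^T|}<v^{-1/5}.
\]
\end{lemma}

\begin{lemma}[{cf.\ \cite[Lemma 2.10]{OL}}]\label{inv}
If $s=t$, then every involution $g\in\Aut(\mc S)$ fixes a point or a line.
\end{lemma}

\begin{proof}
Let $f_0$ be the number of points fixed by $g$, and $f_1$ the number of other points that are collinear with their image. Benson's theorem \cite[1.9.1]{PT} states that $(t+1)f_0+f_1\equiv st+1\pmod{s+t}$. If $g$ fixes no point and no line, then $f_0=f_1=0$, because the line joining a point to its image would be fixed. Then $2s$ divides $s^2+1$, which is false for $s>1$.
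\end{proof}

\subsection{Polynomials of cyclotomic type}

We say that $V\in\Z[X]$ is of \emph{cyclotomic type} if it is monic and each of its roots is zero or a root of unity. There are finitely many such polynomials of each degree $n$, and they satisfy $(x-1)^n\le V(x)\le(x+1)^n$ for $x\ge1$. The constant term $V(0)$ is $0$ or $\pm1$. If $V(0)=1$, then $V$ is palindromic, that is, $X^nV(1/X)=V(X)$. Every monic divisor of $V$ in $\Q[X]$ is again of cyclotomic type.

\begin{lemma}\label{const}
Let $\ps,\pt\in\Q[X]$ be nonconstant and let $c_1,c_2$ be positive integers. Suppose that $c_1(\ps+1)(\ps\pt+1)$ and $c_2(\pt+1)(\ps\pt+1)$ are of cyclotomic type. Then these two polynomials do not both vanish at $0$.
\end{lemma}

\begin{proof}
Suppose that they do. The leading coefficients $\lambda$ of $\ps$ and $\mu$ of $\pt$ satisfy $c_1\lambda^2\mu=c_2\lambda\mu^2=1$. So they are positive and $(\lambda\mu)^{-3}=c_1c_2$, whence $\lambda\mu=1/c$ for a positive integer $c$. Write
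\[
\ps+1=\lambda A,\qquad\pt+1=\mu B,\qquad\ps\pt+1=C/c,
\]
where $A$, $B$ and $C$ are of cyclotomic type.

If $C(0)\ne0$, then $\ps(0)=\pt(0)=-1$, and so $C(0)=2c$, which is impossible. Hence $\ps(0)\pt(0)=-1$. Write $\ps(0)=m/n$ with $m,n$ coprime nonzero integers. Then
\[
\frac{A(0)B(0)}c=(\ps(0)+1)(\pt(0)+1)=\frac{m^2-n^2}{mn}.
\]
The last fraction is in lowest terms, and $m^2-n^2\ne\pm1$. Therefore $A(0)B(0)=0$, and by symmetry we may assume that $A(0)=0$. Now $\ps(0)=-1$ and $\pt(0)=1$, so $\mu=2$ and $\lambda=1/(2c)$. The identity $\ps\pt+1=(\ps+1)(\pt+1)-(\ps+1)-(\pt+1)+2$ becomes
\[
A=2(AB-C-2cB+2c).
\]
This is a contradiction, since $A$ is monic and $A,B,C\in\Z[X]$.
\end{proof}

\begin{lemma}\label{mono}
Let $\ps,\pt\in\Q[X]$ be nonconstant and let $c$ be a positive integer. Suppose that $(\ps+1)(\ps\pt+1)$ and $c(\pt+1)(\ps\pt+1)$ are of cyclotomic type, and that $\ps(\pt+1)$ and $\ps^2\pt$ have nonnegative coefficients and vanish at $0$. Then $\ps$ and $\pt$ are powers of $X$.
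\end{lemma}

\begin{proof}
As in the previous proof, $\ps$ and $\pt$ have positive leading coefficients. The vanishing hypothesis forces $\ps(0)=0$. So $\ps+1$ and $\ps\pt+1$ have constant term $1$, and they are monic because their roots have modulus $1$. Thus $\ps+1$, $\pt+1$ and $\ps\pt+1$ are all of cyclotomic type, and in particular $\pt(0)\le0$. The lowest nonzero coefficient of $\pt$ is positive, since this holds for $\ps^2\pt$. Hence $\pt(0)=0$. The lowest nonzero coefficient of $\ps$ now equals that of $\ps(\pt+1)$, so it is positive too. Moreover, $\ps+1$, $\pt+1$ and $\ps\pt+1$ are palindromic.

Let $\ps$ and $\pt$ have degrees $m$ and $n$, and vanish at $0$ to orders $i$ and $j$. Either $\ps=X^m$, or $i<m$ and the second highest term of $\ps$ is a positive multiple of $X^{m-i}$. The analogous statement holds for $\pt$. Suppose that at least one of $\ps,\pt$ is not a power of $X$, and let $k$ be the least order of vanishing at $0$ among those that are not. Then $X^{m+n-k}$ has a positive coefficient in $\ps\pt$. As $\ps\pt+1$ is palindromic, $X^k$ occurs in it. This is impossible, because $0<k<i+j$.
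\end{proof}

\subsection{Runge's method}

The \emph{height} of a polynomial is the largest absolute value of its coefficients. We use the following case of a theorem of Runge \cite{Runge}, in the quantitative form due to Hilliker and Straus \cite{HS} and Walsh \cite{Walsh}.

\begin{lemma}[\cite{HS,Walsh}]\label{runge}
For each $\delta$ there is a computable $e$ such that the following holds. Let $F\in\Z[X,Y]$ be irreducible over $\Q$, of total degree at most $\delta$ and height at most $m$, where $m\ge2$. Suppose that $F$ involves $Y$, and that the coefficient of the highest power of $Y$ is a nonconstant polynomial in $X$. Then every integer solution of $F(x,y)=0$ satisfies $|x|\le m^e$.
\end{lemma}

\begin{lemma}\label{cubic}
For each $\delta$ there is a computable $e$ such that the following holds. Let $F=\sum_{i=0}^3f_i(X)Y^i\in\Z[X,Y]$ have total degree at most $\delta$ and height at most $m$, where $m\ge2$. Suppose that $f_3$ is nonconstant and that $f_1$ or $f_2$ is a nonzero constant. Let $x>m^e$ and $y$ be integers such that $F(x,Y)$ is a cubic whose only real root is $y$, and this root is simple. Then there is $\mathsf y\in\Q[X]$ with $F(X,\mathsf y(X))=0$ and $\mathsf y(x)=y$.
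\end{lemma}

\begin{proof}
Let $F_1$ be an irreducible factor of $F$ in $\Z[X,Y]$ that vanishes at $(x,y)$. It involves $Y$, since $F(x,Y)\ne0$. By Gelfond's inequality, its height is at most $m$ times a constant depending on $\delta$. So for suitable $e$, Lemma \ref{runge} shows that the leading coefficient of $F_1$ with respect to $Y$ is constant.

If $F_1$ has degree $3$ in $Y$, then $F/F_1\in\Z[X]$ divides every $f_i$. It is therefore constant, and so is $f_3$, a contradiction. If $F_1$ has degree $2$ in $Y$, then $F/F_1$ gives a second real root of $F(x,Y)$, counted with multiplicity, again a contradiction. Hence $F_1$ is linear in $Y$, and its root is the required polynomial.
\end{proof}

\section{Maximal subgroups of groups of Lie type}\label{sec:max}

Let $\bG$ be a simple algebraic group of adjoint type over $\overline{\mathbb F}_p$, with root system $\Phi$ and dimension $d$, viewed in its adjoint representation. Let $\sigma$ be the Frobenius map of an $\mathbb F_q$-structure on $\bG$, and suppose that $T=O^{p'}(\bG^\sigma)$ is simple. This covers the simple groups of Lie type other than the Suzuki and Ree groups. In this section, \emph{bounded} means bounded by a computable function of $\Phi$. For example, $z=|\bG^\sigma:T|$ is bounded.

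If $\mathbf H$ is a connected reductive $\sigma$-stable subgroup of $\bG$, then $|\mathbf H^\sigma|=h(q)$, where $h$ is of cyclotomic type, has degree $\dim\mathbf H$, and vanishes at $0$ to order equal to the number of positive roots of $\mathbf H$ \cite[\S2.9]{Carter}. We write $|\bG^\sigma|=f(q)$ for the case $\mathbf H=\bG$.

\subsection{Parabolic subgroups}

The following is a standard consequence of the Bruhat decomposition and the order formula; see \cite[Chapter 2]{Carter}.

\begin{lemma}\label{bruhat}
Let $W$ be the Weyl group of the $BN$-pair of $T$, and let $H\ge B$ be the parabolic subgroup corresponding to $W_J<W$. Then $B$ has $k=|W:W_J|$ orbits on the cosets of $H$. Their lengths are $q^{n_1},\dots,q^{n_k}$, where $n_1=0$ and $n_i>0$ for $i>1$. The polynomial $\sum_iX^{n_i}$ is of cyclotomic type and has degree at most $d$.
\end{lemma}

\subsection{The other maximal subgroups}

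Let $\mc A$ be the group of abstract automorphisms of $\bG$ generated by the bijective endomorphisms of the algebraic group $\bG$. We need three facts from \cite[1.15.7, 2.5.4, 2.5.7]{GLS}.
\begin{itemize}
\item Each element of $\mc A$ is the product of an inner automorphism, a power of the standard Frobenius map, and either a graph automorphism (possibly trivial) or the inverse of the exceptional isogeny. The last occurs only for $(\Phi,p)=(B_2,2)$, $(F_4,2)$ and $(G_2,3)$.
\item Every automorphism of $T$ extends to an element of $C_{\mc A}(\sigma)$.
\item If $\sigma_0$ is a Steinberg endomorphism and $(\bG^{\sigma_0})'$ is simple, then the centralizer of $(\bG^{\sigma_0})'$ in $\mc A$ is $\langle\sigma_0\rangle$.
\end{itemize}
We also use the theorem of Larsen and Pink, with the explicit bounds of Bajpai and Dona. The degree of a variety is the sum of the degrees of its irreducible components.

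\begin{lemma}[{\cite[Theorem 0.5]{LP}, \cite[Section 6]{BD}}]\label{LP}
Let $H$ be a finite subgroup of $\bG$. Either $H$ lies in a proper closed subgroup of bounded degree (possibly finite), or there is a Steinberg endomorphism $\sigma_0$ such that $(\bG^{\sigma_0})'$ is simple and $(\bG^{\sigma_0})'\le H\le\bG^{\sigma_0}$.
\end{lemma}

The division of maximal subgroups in the next proof is familiar from \cite{Asch,LS}. What matters for us is that $c$ is an \emph{integer}.

\begin{lemma}\label{index}
There is a bounded $\kappa\ge z$ such that the following holds for $q>\kappa$. Let $G$ be almost simple with socle $T$, let $M$ be a maximal subgroup of $G$ not containing $T$, and put $H=M\cap T$. Then either $H$ is parabolic, or there are positive integers $r$ and $c\le\kappa$, and a polynomial $h$ of cyclotomic type and degree at most $d$, such that $q^{1/r}$ is an integer, $f(X^r)/h(X)$ vanishes at $0$, and
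\[
|T:H|=\frac{f(q)}{c\,h(q^{1/r})},\qquad|H|\le\kappa q^{2d/r}.
\]
\end{lemma}

\begin{proof}
We begin with two observations. First, if $H\le K<T$ and $M$ normalizes $K$, then $K=H$. Indeed $MK\cap T=K$, so $MK\ne G$, and hence $MK=M$. Secondly, if $L\le\bG^\sigma$ and $T\cap L\le H$, then
\begin{equation}\label{eq:c}
|T:H|=\frac{f(q)}{c\,|L|},\qquad\text{where }c=|\bG^\sigma:TL|\cdot|H:T\cap L|.
\end{equation}
The bound on $|H|$ will follow from the formula for the index, since $h(y)\le(y+1)^d\le y^{2d}$ for $y\ge2$. We now apply Lemma \ref{LP}.

\smallskip
\textbf{Case 1: $T_0\le H\le\bG^{\sigma_0}$, where $T_0=(\bG^{\sigma_0})'$ is simple.} As $\sigma$ centralizes $T_0$, we have $\sigma=\sigma_0^k$, and $k\ge2$ because $H\ne T$. The group $T_0=H'$ is normalized by $M$, so $H=N_T(T_0)$ by the first observation. Hence $H=T\cap L$ with $L=\bG^{\sigma_0}$, and $c\le z$ in \eqref{eq:c}.

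If $L$ is a Suzuki or Ree group, then $k$ is even and we put $r=k/2$. Otherwise we put $r=k$. In both cases $q^{1/r}$ is an integer, and the order formula for $L$ gives $|L|=h(q^{1/r})$ with $h$ of cyclotomic type and degree at most $d$. The order of vanishing of $h$ at $0$ is $1/k$ times that of $f(X^r)$, as required.

\smallskip
\textbf{Case 2: $H$ lies in a proper closed subgroup $\mathbf Y$ of bounded degree.} Let $\Gamma$ be the preimage of $M$ in $C_{\mc A}(\sigma)$, so that $\sigma\in\Gamma$, and put $\mathbf Z=\bigcap_{\gamma\in\Gamma}\mathbf Y^\gamma$. This is a $\Gamma$-invariant closed subgroup containing $H$.

Inner and graph automorphisms act linearly on matrices, and the standard Frobenius map acts entrywise by a field automorphism, so all of these preserve degrees. Taking the preimage under one of the three exceptional isogenies multiplies the degree by at most a bounded factor. Thus every $\mathbf Y^\gamma$ has bounded degree. By B\'ezout's theorem the same is true of their intersection \cite[Section 2]{BD}, and so $|\mathbf Z:\mathbf Z^\circ|$ is bounded. For $\kappa$ large enough,
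\[
|\mathbf Z^\sigma|\le|\mathbf Z:\mathbf Z^\circ|\,(q+1)^{d-1}<|T|.
\]
The first observation now gives $H=T\cap\mathbf Z$.

If $\mathbf Z^\circ$ is not reductive, then the $\sigma$-fixed points of its unipotent radical form a nontrivial normal $p$-subgroup of $H$. So $H=N_T(O_p(H))$ by the first observation, and $H$ is parabolic by the Borel--Tits theorem \cite[3.1.5]{GLS}.

Suppose that $\mathbf Z^\circ$ is reductive (possibly trivial). Take $L=(\mathbf Z^\circ)^\sigma$ and $r=1$, and write $|L|=h(q)$. In \eqref{eq:c} we have $c\le z|\mathbf Z:\mathbf Z^\circ|$. It remains to show that $\mathbf Z^\circ$ has fewer positive roots than $\bG$. If not, the unipotent radicals of two opposite Borel subgroups of $\mathbf Z^\circ$ are maximal unipotent subgroups of $\bG$ with trivial intersection. They are then opposite in $\bG$ and generate $\bG$, contrary to $\mathbf Z\ne\bG$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

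Let $G\le\Aut(\mc S)$ be primitive on points and lines. By \cite[Theorem 1.1]{BGMRS}, $G$ is almost simple. Its socle $T$ is transitive on points and on lines. Fix a point $\alpha$ and a line $\ell$. Then $G_\alpha$ and $G_\ell$ are maximal subgroups of $G$ not containing $T$, and
\[
v=|T:T_\alpha|=(s+1)(st+1),\qquad w=|T:T_\ell|=(t+1)(st+1).
\]
Since $v\le|T|$, we are free to discard finitely many groups $T$. We may also assume that $v,w>27$, so that Lemma \ref{fix} and its dual apply. By \cite{ABG,Aru}, $T$ is not ${}^2B_2(2^{2m+1})$, ${}^2G_2(3^{2m+1})$ or ${}^2F_4(2^{2m+1})$ with $m\ge1$. By the classification of the finite simple groups, we may therefore assume that $T$ is alternating or is one of the groups in Section \ref{sec:max}.

\subsection{The case when $T$ has large degree or large rank}

In this subsection, $T$ is either $\mathrm A_n$ or a classical group whose natural module has dimension $n$ over $\mathbb F_Q$. All implied constants are absolute and computable. The use of Lemma \ref{fix} to exclude large stabilizers follows \cite{BPP,BFL}.

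If $T$ is classical, then $|T|\ge Q^{n^2/3}$ for large $n$. We say that $g\in T$ has \emph{rank at most $\nu$} if it is the image of a matrix $\hat g$ such that $\hat g-1$ has rank at most $\nu$. Counting such matrices gives
\begin{equation}\label{eq:class}
|g^T|\le Q^{2n\nu}.
\end{equation}
Long root elements have rank at most $2$.

\begin{lemma}\label{small}
If $n$ is large enough, then $|T_\alpha|$ and $|T_\ell|$ are less than $|T|^{1/14}$.
\end{lemma}

\begin{proof}
By duality it suffices to consider $T_\alpha$.

\smallskip
\textbf{Case 1: $T=\mathrm A_n$.} Let $g$ be a double transposition, so that $|g^T|\le n^4$. If $G_\alpha$ is intransitive on $\{1,\dots,n\}$, then $T_\alpha$ contains $\mathrm A_m$ for some $m\ge n/2$. Hence it contains at least $1/20$ of $g^T$ when $n$ is large. As $v\ge n$, this contradicts Lemma \ref{fix}. If $G_\alpha$ is the stabilizer of a partition into $b$ blocks of size $a$, then it meets $g^T$, and $v\ge(b!)^{a-1}\ge2^{n/4}$. This also contradicts Lemma \ref{fix}. So $G_\alpha$ is primitive, and $|T_\alpha|<4^n<|T|^{1/14}$ by \cite{PS}.

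\smallskip
\textbf{Case 2: $T$ is classical and $G_\alpha$ is a subspace subgroup.} This means one of two things. Either $G_\alpha$ is the stabilizer of a subspace of dimension $k$ or $n-k$, or of a pair of such subspaces, where $1\le k\le n/2$; or $T$ is symplectic in characteristic $2$ and $G_\alpha$ is of orthogonal type, in which case we put $k=1$. The order formulae \cite[\S\S4.1, 4.8]{KL} give $v\ge Q^{kn/5}$ for large $n$. We claim that some long root element $g$ satisfies
\[
|g^T\cap T_\alpha|/|g^T|\ge Q^{-O(k)}.
\]
This contradicts Lemma \ref{fix} when $n$ is large.

The group $T_\alpha$ always contains long root elements, so for $k>n/4$ the claim follows from \eqref{eq:class}. For $k\le n/4$ we count. A classical group of dimension $m$ has $Q^{\lambda m+O(1)}$ long root elements, where $\lambda=2$ for linear and orthogonal groups and $\lambda=1$ for symplectic and unitary groups. If $T_\alpha$ is reducible, then it contains a naturally embedded classical group of the same kind as $T$ and of dimension at least $n-2k$. An orthogonal subgroup of a symplectic group in characteristic $2$ contains $Q^{n+O(1)}$ transvections. The claim follows in both situations.

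\smallskip
\textbf{Case 3: $T$ is classical and $G_\alpha$ is not a subspace subgroup.} Suppose that $|T_\alpha|\ge|T|^{1/14}\ge Q^{n^2/42}$. We apply Aschbacher's theorem \cite{Asch}, in the notation of \cite{KL}. A non-geometric maximal subgroup has order at most $\max(Q^{3n},(n+2)!)$ by \cite{Lie}, and the members of $\mc C_6$ and $\mc C_7$ have order $Q^{O(n)}$. So these do not occur for large $n$. A $\mc C_2$-subgroup with $m$ summands, a $\mc C_3$-subgroup of degree $m$, and a $\mc C_4$-subgroup whose smaller tensor factor has dimension $m$ all have order at most $Q^{n^2/m+O(n\log n)}$. Hence $G_\alpha$ is one of these with $m\le42$, or it lies in $\mc C_5\cup\mc C_8$.

In each of these cases, \cite[Chapter 4]{KL} shows that $|T_\alpha|\le|T|^{2/3}$ for large $n$. It also shows that $T_\alpha$ contains the long root elements of a classical group acting on a summand, over an extension field, on the larger tensor factor, over a subfield, or on the whole module. Such an element $g$ has rank at most $84$. Thus $|g^T|\le Q^{168n}$ while $v\ge Q^{n^2/9}$, contrary to Lemma \ref{fix}.
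\end{proof}

\begin{lemma}\label{rank}
The integer $n$ is bounded by a computable absolute constant.
\end{lemma}

\begin{proof}
Let $n$ be large. We have $|T_\alpha|(s+1)=|T_\ell|(t+1)$. If $s\ne t$, then Lemmas \ref{ratio} and \ref{small} give $|T|=v|T_\alpha|\le64|T|^{13/14}$, which is false. So $s=t$.

Choose an involution $g\in T$ as follows. In $\mathrm A_n$ take a double transposition. In a classical group take a long root element if $Q$ is even, and an element with a $4$-dimensional $(-1)$-eigenspace if $Q$ is odd. Then $|g^T|$ is at most $n^4$ or $Q^{8n}$, respectively. By Lemma \ref{inv} and duality, we may assume that $g$ fixes a point. Since $v>|T|^{13/14}$, this contradicts Lemma \ref{fix}.
\end{proof}

\subsection{The case when neither stabilizer is parabolic}

This case rests on a statement about the numbers $v$ and $w$ alone, valid for every finite thick generalized quadrangle.

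\begin{lemma}\label{nonpar}
For each $\delta$ there is a computable $e$ such that the following holds. Let $V_1,V_2$ be of cyclotomic type and degree at most $\delta$, with $V_1(0)=V_2(0)=0$. If $v=V_1(x)/c_1$ and $w=V_2(x)/c_2$ for a prime power $x$ and positive integers $c_1,c_2$, then $x\le(2c_1c_2)^e$.
\end{lemma}

\begin{proof}
There are finitely many pairs $(V_1,V_2)$, so we fix one. Suppose that $x>(2c_1c_2)^e$, where $e$ is large. By duality we may assume that $\theta=w/v\ge1$. As $t+1=\theta(s+1)$, the number $s+1$ is a root of
\[
\varphi(u)=u\bigl((u-1)(\theta u-1)+1\bigr)-v.
\]
The first term is at most $2$ for $u\le1$, and it has positive derivative for $u\ge1$. So $s+1$ is the only real root of $\varphi$, and it is simple.

We shall find $\ps,\pt\in\Q[X]$ with $\ps(x)=s$ and $\pt(x)=t$ such that
\begin{equation}\label{eq:id}
c_1(\ps+1)(\ps\pt+1)=V_1,\qquad c_2(\pt+1)(\ps\pt+1)=V_2.
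\end{equation}
Each polynomial $F$ below has height at most a fixed power of $2c_1c_2$, so $x$ is large enough for Lemma \ref{cubic}.

\smallskip
\textbf{Case 1: $V_1\ne V_2$.} Write $V_1=bD$ and $V_2=aD$, where $a,b,D\in\Z[X]$ are monic and $a,b$ are coprime in $\Q[X]$. Then $ab$ is nonconstant. Fix a positive integer $\rho$ in the ideal of $\Z[X]$ generated by $a$ and $b$. The number
\[
y=\frac{\rho c_1(s+1)}{b(x)}=\frac{\rho c_2(t+1)}{a(x)}
\]
is an integer, because both $a(x)y/\rho$ and $b(x)y/\rho$ are integers. Put
\[
F=ab\,Y^3-\rho(c_1a+c_2b)Y^2+2\rho^2c_1c_2Y-\rho^3c_1c_2D.
\]
Under the substitution $u=b(x)Y/(\rho c_1)$, the cubic $F(x,Y)$ is a nonzero multiple of $\varphi(u)$. So Lemma \ref{cubic} provides a root $\mathsf y\in\Q[X]$ of $F$ with $\mathsf y(x)=y$. Define $\ps+1=b\mathsf y/(\rho c_1)$ and $\pt+1=a\mathsf y/(\rho c_2)$. The equation $F(X,\mathsf y)=0$ says that $\mathsf y(\ps\pt+1)=\rho D$, which gives \eqref{eq:id}.

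\smallskip
\textbf{Case 2: $V_1=V_2$.} Write $V_1=XU$. We have $c_1(s+1)=c_2(t+1)$ and $v\ge x/c_1$, so Lemma \ref{ratio} forces $c_1=c_2$ and $s=t$. Hence
\[
c_1(s+1)(s^2+1)=xU(x).
\]
Since $x$ is a prime power and $\gcd(s+1,s^2+1)$ divides $2$, one of $2c_1(s+1)/x$ and $2c_1(s^2+1)/x$ is an integer $y$. Accordingly, put
\[
F=X^2Y^3-4c_1XY^2+8c_1^2Y-8c_1^2U\quad\text{or}\quad F=XY^3-4c_1Y^2+8c_1UY-8c_1U^2.
\]
Here $\varphi(u)=u^3-2u^2+2u-v$. The roots of $F(x,Y)$ correspond to those of $\varphi$ under $u=xY/(2c_1)$ or $u=2U(x)/Y$, respectively, and $y$ corresponds to $s+1$. So Lemma \ref{cubic} again provides a root $\mathsf y\in\Q[X]$ of $F$ with $\mathsf y(x)=y$.

Let $\mathsf u$ be $X\mathsf y/(2c_1)$ or $2U/\mathsf y$, respectively. Then $\mathsf u^3-2\mathsf u^2+2\mathsf u=V_1/c_1$. Since $\Q[X]$ is integrally closed, $\mathsf u$ is a polynomial. Now $\ps=\pt=\mathsf u-1$ satisfies \eqref{eq:id}.

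\smallskip
In both cases $\ps$ and $\pt$ are nonconstant. Indeed, if $\ps$ were constant, then \eqref{eq:id} would give $\deg V_2=2\deg V_1$, contrary to $w\le v^{3/2}$ for large $e$. The same argument applies to $\pt$. Thus \eqref{eq:id} contradicts Lemma \ref{const}.
\end{proof}

\subsection{The case when a stabilizer is parabolic}

We return to the notation of Section \ref{sec:max}. For classical groups, maximal parabolic point stabilizers are also treated in \cite{BFL}, for all $q$.

\begin{lemma}\label{par}
For each root system $\Phi$ and positive integer $N$ there is a computable $e$ such that the following holds. Suppose that $T_\alpha$ is parabolic, that $x=q^{1/N}$ is an integer, and that $w=V_2(x)/c_2$, where $c_2$ is a positive integer and $V_2$ is of cyclotomic type and degree at most $dN$. If $x>(2c_2)^e$, then the conclusion of Theorem \ref{main} holds.
\end{lemma}

\begin{proof}
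By Lemma \ref{bruhat}, $v=V_1(x)$ with $V_1=\sum_iX^{Nn_i}$. Apart from $\alpha$, there are $s(t+1)$ points collinear with $\alpha$ and $s^2t$ points not collinear with $\alpha$. Each of these two sets is a union of orbits of a Borel subgroup $B\le T_\alpha$. Hence
\[
s(t+1)=R_1(x),\qquad s^2t=R_2(x),
\]
where $R_1$ and $R_2$ are nonempty sums of terms $X^{Nn_i}$ with $n_i>0$. There are finitely many possibilities for $(V_1,V_2,R_1,R_2)$, so we fix one and take $e$ large.

Write $V_2=(R_1+1)P+R_0$ in $\Q[X]$ with $\deg R_0<\deg R_1$, and let $m$ be a common denominator for the coefficients of $P$ and $R_0$. The identity $w-1=t(st+s+1)$ gives
\[
V_2(x)-c_2=c_2t\,(R_1(x)+1).
\]
So $R_1(x)+1$ divides $m(R_0(x)-c_2)$. For large $e$, this integer has absolute value less than $R_1(x)$, and hence $R_0(x)=c_2$. As $x>(2c_2)^e$, the polynomial $R_0$ must be constant. In particular $c_2$ is determined by $V_2$ and $R_1$, and $t=P(x)/c_2$.

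Put $\pt=P/c_2$ and $\ps=R_1/(\pt+1)$. These depend only on the data we fixed, and they take the values $t$ and $s$ at $x$. A rational function over $\Q$ that is not a polynomial takes no integer value at integers beyond a computable bound, so $\ps\in\Q[X]$. The equations
\[
(\ps+1)(\ps\pt+1)=V_1,\qquad c_2(\pt+1)(\ps\pt+1)=V_2,\qquad\ps^2\pt=R_2
\]
hold at the large integer $x$, so they hold identically. Neither $\ps$ nor $\pt$ is constant, since otherwise Lemma \ref{param}(3) would bound $v$, and hence $x$. By Lemma \ref{mono}, $\ps$ and $\pt$ are powers of $X$. Therefore
\[
|W:W_J|=V_1(1)=4.
\]

A proper parabolic subgroup of an irreducible Weyl group of rank $k$ has index at least $k+1$. Inspecting ranks at most $3$, we find that $(W,W_J)$ has type $(A_3,A_2)$ or $(B_2,A_1)$. In the first case $T=\PSL_4(q)$ is $2$-transitive on points. This is impossible, because $\mc S$ has both collinear and non-collinear pairs.

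So $T$ is $\PSp_4(q)$, $\PSU_4(q)$ or $\PSU_5(q)$, and $T_\alpha$ is a maximal parabolic subgroup. We may therefore identify the points of $\mc S$ with those of a classical quadrangle $\mc S_0$ associated with $T$. The group $T_\alpha$ has just two orbits on the remaining points. In any thick generalized quadrangle $s(t+1)<s^2t$, so the smaller orbit is the set of points collinear with $\alpha$, both in $\mc S$ and in $\mc S_0$. Thus the two quadrangles have the same collinearity graph. Their lines are the maximal cliques of this graph, and so $\mc S\cong\mc S_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{rank}, it suffices to fix a root system $\Phi$, take $T$ as in Section \ref{sec:max}, and prove the conclusion when $q$ exceeds a computable bound. Let $r_1$ and $r_2$ be the integers $r$ that Lemma \ref{index} attaches to $T_\alpha$ and $T_\ell$, where we put $r=1$ for a parabolic subgroup. By duality we may assume that $r_1\le r_2$.

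Let $H$ be either stabilizer, with its integer $r$, and suppose that $x=q^{1/N}$ is an integer. We have two ways to write $|T:H|=V(x)/c$, with $c$ a positive integer and $V$ of cyclotomic type and degree at most $dN$.
\begin{itemize}
\item[(i)] Suppose that $r$ divides $N$ and that $q$ is large in terms of $\Phi$ and $N$. Then we may take $c\le\kappa$, with $V(0)=0$ unless $H$ is parabolic. For parabolic $H$ this is Lemma \ref{bruhat}. Otherwise we use Lemma \ref{index} and take $V=f(X^N)/h(X^{N/r})$. This is a polynomial, because its value at the large integer $x$ is an integer.
\item[(ii)] If $H$ is not parabolic, then we may take $V=f(X^N)$ and $c=z|H|\le\kappa^2x^{2dN/r}$. Here also $V(0)=0$.
\end{itemize}
Write $c_1$ and $c_2$ for the values of $c$ obtained for $T_\alpha$ and $T_\ell$.

Let $e(N)\ge1$ be a nondecreasing function that serves as $e$ both in Lemma \ref{nonpar}, with $\delta=dN$, and in Lemma \ref{par}. Put $\rho_1=8d\,e(1)$ and $\rho_2=4d\rho_1e(\rho_1)$. We choose $N$ as follows.
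\begin{itemize}
\item If $r_1\ge\rho_1$, take $N=1$ and use (ii) for both stabilizers.
\item If $r_1<\rho_1$ and $r_2\ge\rho_2$, take $N=r_1$, and use (i) for $T_\alpha$ and (ii) for $T_\ell$.
\item If $r_1<\rho_1$ and $r_2<\rho_2$, take $N=\operatorname{lcm}(r_1,r_2)$ and use (i) for both.
\end{itemize}
In every case $N$ is bounded in terms of $\Phi$, the number $x=q^{1/N}$ is a power of $p$, and
\[
c_1c_2\le\kappa^4x^{1/(2e(N))}.
\]
So $x>(2c_1c_2)^{e(N)}$ once $q$ is large enough. By Lemma \ref{nonpar}, one of $T_\alpha$ and $T_\ell$ is parabolic. The theorem now follows from Lemma \ref{par} or its dual.
\end{proof}

\end{document}
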